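\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Quasiconformal snowflaking and dimension distortion]{Quasiconformal snowflaking and sharp dimension distortion in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quasiconformal map of $\R^N$, $N\ge2$, preserves the Hausdorff dimension of almost every translate of an arbitrary Borel set, and we find sharp bounds for the dimension of the exceptional translations.

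In the opposite direction, we show that a set $X\subset\R^N$ can be snowflaked with exponent $\alpha\in(0,1)$ by a quasiconformal map of $\R^N$ if and only if its Assouad dimension is less than $\alpha N$. It follows that the known distortion bound for the fibers of a product is sharp for all Ahlfors regular factors, and that the $\alpha$-snowflake of $\R^m$ has a bi-Lipschitz embedding in $\R^N$ exactly when $N>m/\alpha$. We also construct maximally large families of parallel planes with purely unrectifiable images. This strengthens theorems of Bishop, Hakobyan and Williams and answers four of their questions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dimension preservation for translates of Borel sets}
A quasiconformal map of $\R^N$, $N\ge2$, can change the Hausdorff dimension of a set, but it rarely does so once the set is moved at random. For a segment this follows from absolute continuity on lines. Bishop, Hakobyan and Williams \cite[Theorem 1.1]{BHW} proved it for every bounded Ahlfors regular set. We first show that no regularity is needed.

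\begin{theorem}\label{thm:ae}
Let $f$ be a quasiconformal map of $\R^N$, $N\ge2$, and let $E\subset\R^N$ be any Borel set. Then $\dim_Hf(y+E)=\dim_HE$ for Lebesgue almost every $y\in\R^N$.
\end{theorem}

We deduce this from a sharp estimate for the exceptional translations. By Gehring's theorem \cite{Ge} there are $p,q>N$ with $f\in W^{1,p}_\loc$ and $f^{-1}\in W^{1,q}_\loc$. Let $d=\dim_HE$, and for $d'\in(0,N)$ put
\begin{align}
\calE&=\{y:\dim_Hf(y+E)>d'\},&\beta&=N-p\Big(1-\frac d{d'}\Big)&&\text{if }d'>d,\label{eq:up}\\
\calE&=\{y:\dim_Hf(y+E)<d'\},&\beta&=N-(q-N)\Big(\frac d{d'}-1\Big)&&\text{if }d'<d.\label{eq:down}
\end{align}

\begin{theorem}\label{thm:exc}
The following hold in each of the cases \eqref{eq:up} and \eqref{eq:down}.
\begin{enumerate}
\item If $\beta>d$ then $\dim_H\calE\le\beta$. If $\beta\le d$ then $\calE$ is empty.
\item Let $d$, $d'$ and $p$ (respectively $q$) be given with $\beta>d>0$. For every $t<\beta$ there are a compact Ahlfors $d$-regular set $E$ and a quasiconformal map $f$ with $f\in W^{1,p}_\loc$ (respectively $f^{-1}\in W^{1,q}_\loc$) such that $\dim_H\calE>t$.
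\end{enumerate}
\end{theorem}

Both theorems are proved in Section \ref{sec:translates}. In case \eqref{eq:up} we have $\beta<Nd/d'$, so Question 9.2 of \cite{BHW} has a positive answer, even for Borel sets. The assertion for $\beta\le d$ is the classical estimate of Gehring and V\"ais\"al\"a \cite{GV}. When $E$ is a plane, the bound in case \eqref{eq:up} is due to Balogh, Monti and Tyson \cite{BMT}, and like them we combine Morrey's inequality with Frostman's lemma. See \cite{Ty} for a recent survey.

\subsection{Snowflaking by quasiconformal maps}
The upper bounds above have short proofs. It is harder to construct maps that expand a given set as much as such bounds permit. Our main theorem does this for every set of Assouad dimension $\dim_AX<N$. We write $d_X(x)=\dist(x,X)$.

\begin{theorem}\label{thm:snow}
Let $N\ge2$ and $0<\alpha<1$, and let $X\subset\R^N$ be nonempty. The following are equivalent.
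\begin{enumerate}
\item $\dim_AX<\alpha N$.
\item There is a quasiconformal map $f$ of $\R^N$ with $|f(x)-f(y)|\simeq|x-y|^\alpha$ for all $x,y\in X$.
\item There is a quasiconformal map $f$ of $\R^N$ with
\begin{equation}\label{eq:snow}
|f(x)-f(y)|\simeq|x-y|\,\big(|x-y|+d_X(x)\big)^{\alpha-1}\quad\text{for all distinct }x,y\in\R^N.
\end{equation}
\end{enumerate}
A map as in {\rm(3)} lies in $W^{1,p}_\loc$ whenever $p(1-\alpha)<N-\dim_AX$.
\end{theorem}

Such maps were known for special sets. For standard Cantor sets they go back to \cite{GV}. For a line in $\R^N$ they were built by Wu \cite{Wu} and by Romney and Vellis \cite{RV}. David and Toro \cite{DT} treated hyperplanes, for $\alpha$ close to $1$. Theorem \ref{thm:snow} assumes neither flatness nor self-similarity, and it covers the whole range of exponents.

It also determines where Euclidean snowflakes embed.

\begin{corollary}\label{cor:embed}
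Let $m\ge1$ and $0<\alpha<1$. The space $(\R^m,|x-y|^\alpha)$ has a bi-Lipschitz embedding in $\R^N$ if and only if $N>m/\alpha$.
\end{corollary}

The case $m=1$ is due to Assouad \cite[Proposition 4.12]{As}; see \cite{DPT} for a discussion of the problem. Naor and Ren \cite{NR} obtain dimension $O(m/\alpha)$ with universally bounded distortion. Our distortion is not universally bounded, but as far as we know the exact dimension is new for $m\ge2$.

\subsection{Sharpness of dimension distortion bounds in space}
Let $E\subset\R^m$ and $S\subset\R^{N-m}$ be Ahlfors regular, of dimensions $d$ and $t$. By \cite[Corollary 1.6]{BHW}, every quasiconformal map of $\R^N$ satisfies
\begin{equation}\label{eq:fiber}
\inf_{y\in S}\dim_Hf(E\times\{y\})\le\frac{Nd}{d+t}.
\end{equation}
For $N=2$, $E=\R$ and particular Cantor sets $S$, Theorem 1.7 of \cite{BHW} shows that this is sharp in a strong sense: one map expands the dimension of every Borel subset of $\R\times S$ by nearly the extremal factor. That construction uses conformal maps. Balogh, Tyson and Wildrick \cite{BTW} proved sharpness for lines in $\R^N$ by expanding a Cantor subset of each line. Question 9.4 of \cite{BHW} asks whether the strong form holds for $E=\R^m$ in higher dimensions, for some $S$. It holds for all $E$ and $S$.

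\begin{corollary}\label{cor:product}
Let $E$ and $S$ be as above, with $0<d+t<N$. For all sufficiently small $\eps>0$ there is a quasiconformal map $f$ of $\R^N$ such that
\[
\dim_Hf(A)=(1-\eps)\frac N{d+t}\dim_HA\quad\text{for every }A\subset E\times S.
\]
In particular, \eqref{eq:fiber} is sharp for every such pair $E,S$.
\end{corollary}

Theorem \ref{thm:snow} and both corollaries are proved in Section \ref{sec:snow}.

\subsection{Unrectifiable images of planes}
Theorem 1.9 of \cite{BHW} gives very large families of parallel lines in $\R^2$ whose images contain no rectifiable arcs, and Question 9.5 there asks for an analogue in space. For a single plane, images without rectifiable curves were constructed in \cite{Bi1,DT}. Call a set \emph{purely unrectifiable} if, for every integer $j\ge1$, it has no $j$-rectifiable subset of positive $\calH^j$ measure.

\begin{theorem}\label{thm:gauge}
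Let $1\le m<N$, and let $h$ be an increasing function with $h(t)/t^{N-m}\to\infty$ as $t\to0$. There are a compact set $S\subset[0,1]^{N-m}$ of infinite Hausdorff $h$-measure and a $K$-quasiconformal map $f$ of $\R^N$, with $K=K(N)$, such that $f(\R^m\times\{y\})$ is purely unrectifiable for every $y\in S$.
\end{theorem}

\subsection*{The method}
For $N\ge3$ there are too few conformal maps to imitate the planar constructions, and distortion tends to accumulate from one scale to the next. We allow a large distortion, and keep track only of upper bounds for the derivatives and a lower bound for the Jacobian. Where the Jacobian becomes too small, the derivative almost annihilates some direction. Stretching a neighborhood of $X$ in that direction restores the Jacobian and hardly changes the derivative. The losses are polynomial, with exponents that depend only on $N$ and an upper bound for $\dim_AX$. This gives Theorem \ref{thm:snow} for $\alpha$ near $1$, and a finite composition of such maps reaches every admissible $\alpha$.

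Several ingredients have precedents. Corrections at rapidly separated scales are modeled on Nash \cite{Na}, and colored nets on Assouad \cite{As}. Stretching small planar sets to increase a Jacobian appears in \cite{ACP,FK}. Random perturbation is used to obtain quantitative general position in \cite{GG}.

\medskip
Section \ref{sec:prelim} collects background, and Section \ref{sec:jac} contains the basic construction. Sections \ref{sec:snow}, \ref{sec:translates} and \ref{sec:gauge} prove the results stated above. In Section \ref{sec:remarks} we show that condition $N^{-1}$ cannot be dropped from \cite[Theorem 1.2]{BHW}, and we pose two questions.

\section{Dimensions and mappings}\label{sec:prelim}

\subsection{Hausdorff and Assouad dimension}
Balls $B(x,r)$ are closed, $|A|$ is Lebesgue measure, and $[X]_r=\{x:d_X(x)\le r\}$. We write $u\lesssim v$ if $u\le Cv$ for a constant $C$, and $u\simeq v$ if $u\lesssim v\lesssim u$.

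Frostman's lemma \cite[Theorem 8.8]{Ma} states that a Borel set of Hausdorff dimension greater than $\sigma$ carries a compactly supported probability measure $\nu$ with $\nu(B(x,r))\lesssim r^\sigma$. We call $\nu$ a \emph{$\sigma$-Frostman measure}. Sets of dimension less than $\sigma$ are $\nu$-null.

A set $X\subset\R^N$ is \emph{$(s,C_0)$-homogeneous} if $X\cap B(x,R)$ can be covered by at most $C_0(R/r)^s$ balls of radius $r$, for all $x\in\R^N$ and $0<r\le R$. This property is invariant under similarities. The \emph{Assouad dimension} $\dim_AX$ is the infimum of the $s$ for which it holds with some $C_0$.

A set $X$ is \emph{Ahlfors $d$-regular} if $\calH^d(X\cap B(x,r))\simeq r^d$ for $x\in X$ and $0<r<\diam X$; in that case $\dim_AX=\dim_HX=d$. We have $\dim_A(X\times Y)\le\dim_AX+\dim_AY$. If $|f(x)-f(y)|\simeq|x-y|^\alpha$ on $X$, then $f$ multiplies the Hausdorff and Assouad dimensions of all subsets of $X$ by $1/\alpha$.

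\begin{lemma}\label{lem:weight}
If $X\neq\emptyset$ and $0<\gamma<N-\dim_AX$, then for all $x$ and $R$,
\[
\int_{B(x,R)}d_X^{-\gamma}\simeq R^N\big(R+d_X(x)\big)^{-\gamma}.
\]
\end{lemma}

\begin{proof}
The lower bound holds because $d_X\le R+d_X(x)$ on the ball. The upper bound is clear if $d_X(x)\ge2R$. Otherwise choose $s$ with $\dim_AX<s<N-\gamma$. Homogeneity gives $|[X]_r\cap B(x,R)|\lesssim r^{N-s}R^s$ for $r\le R$. Summing over $r=2^{-k}R$ bounds the integral by a constant times $R^{N-\gamma}$.
\end{proof}

\subsection{Quasiconformal maps}
We write $Jf=\det Df$, and $\|\cdot\|$ is the operator norm of a linear or bilinear map. A homeomorphism $f\in W^{1,N}_\loc$ of $\R^N$ is \emph{$K$-quasiconformal} if $\|Df\|^N\le K|Jf|$ almost everywhere. We use the following standard facts; see \cite{He,Va1}. There is $H=H(N,K)$ such that
\begin{equation}\label{eq:qs}
|x-y|\le|x-z|\quad\Longrightarrow\quad|f(x)-f(y)|\le H|f(x)-f(z)|,
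\end{equation}
and the same holds for $f^{-1}$. Consequently, with constants depending only on $N$ and $K$,
\begin{equation}\label{eq:vol}
|f(x)-f(y)|^N\simeq\big|f\big(B(x,|x-y|)\big)\big|.
\end{equation}
A sequence of $K$-quasiconformal maps with $f_k(0)=0$ and $|f_k(e_1)|\simeq1$ has a subsequence that converges locally uniformly to a $K$-quasiconformal map.

For continuous $g\in W^{1,p}_\loc(\R^N,\R^N)$ with $p>N$, Morrey's inequality states that
\begin{equation}\label{eq:morrey}
(\diam g(B))^p\le C(N,p)\,r^{p-N}\int_B\|Dg\|^p
\end{equation}
for every ball $B$ of radius $r$. Moreover \cite{GV,Ka}, for every set $A$,
\begin{equation}\label{eq:GV}
\dim_Hg(A)\le\frac{p\dim_HA}{p-N+\dim_HA}.
\end{equation}

Finally, $\dim_AX<N$ if and only if $X$ is porous \cite{Lu}, and quasiconformal maps of $\R^N$ preserve porosity \cite{Va2}. Hence they preserve the condition $\dim_AX<N$.

\section{Enlarging the Jacobian on a thin set}\label{sec:jac}

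In this section $N\ge2$ and $s\in(0,N)$ are fixed, and
\[
a=\frac{5N}{N-s},\qquad b=6a+2.
\]
The letter $C$ denotes constants depending only on $N$ and $s$, and \emph{small} means less than a positive constant depending only on $N$ and $s$. A \emph{diffeomorphism} is a $C^\infty$ orientation-preserving diffeomorphism of $\R^N$. We write points as $(t,z)\in\R\times\R^{N-1}$.

Call a set $Y\subset B(0,1)$ \emph{$\eps$-thin} if, for every $\delta\in(0,1]$, it can be covered by at most $\eps^{-1}\delta^{-s}$ balls of radius $\delta$. This condition becomes weaker as $\eps$ decreases.

\subsection{Stretching in one direction}
We first find an almost straight curve all of whose translates spend little time near $Y$.

\begin{lemma}\label{lem:curve}
Let $\eta$ be small, let $Y$ be $\eta$-thin, and put $\delta=\eta^a$. There is a smooth $\gamma:\R\to\R^{N-1}$ with $|\gamma|\le\eta$, $|\gamma'|\le\eta$ and $|\gamma''|\le\eta^{-2}$, such that
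\[
\big|\{t:(t,z+\gamma(t))\in[Y]_\delta\}\big|\le\eta\quad\text{for every }z\in\R^{N-1}.
\]
\end{lemma}

\begin{proof}
Fix a smooth $\psi\ge0$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\psi(t-j)=1$. Let $\xi_j$ be independent random vectors, uniformly distributed in the ball $B(0,\eta^5)$ of $\R^{N-1}$. Put $w=\eta^3$ and
\[
\gamma(t)=\sum_j\psi(t/w-j)\,\xi_j.
\]
Then $|\gamma|\le\eta^5$, $|\gamma'|\le C\eta^2$ and $|\gamma''|\le C\eta^{-1}$, which gives the required bounds.

Fix $z$, and let $L(z)=|\{t:(t,z+\gamma(t))\in[Y]_{2\delta}\}|$. For each $t$ one of the coefficients $\psi(t/w-j)$ is at least $1/2$, so the law of $\gamma(t)$ has density at most $C\eta^{-5(N-1)}$. Also $|[Y]_{2\delta}|\le C\eta^{-1}\delta^{N-s}=C\eta^{5N-1}$. By Fubini's theorem,
\[
\mathbb EL(z)\le C\eta^4\le\eta/2.
\]

Write $L(z)=\sum_jL_j$, where $L_j\in[0,w]$ is the contribution of $[jw,(j+1)w]$. Only the intervals meeting $[-2,2]$ contribute, and there are at most $5/w$ of them. The variable $L_j$ depends only on $\xi_j$ and $\xi_{j+1}$. So the terms with $j$ even are independent, and so are those with $j$ odd.

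By Hoeffding's inequality \cite{Ho}, a sum of at most $k$ independent variables with values in $[0,w]$ exceeds its mean by $u$ with probability at most $\exp(-2u^2/(kw^2))$. Applying this to both sums with $u=\eta/4$ gives
\[
\mathbb P\big(L(z)>\eta\big)\le2e^{-1/(40\eta)}.
\]

The ball $\{|z|\le3\}$ has a $\delta$-dense subset with at most $C\eta^{-a(N-1)}$ points. Since $\eta$ is small, some choice of the $\xi_j$ gives $L\le\eta$ at all these points. This proves the assertion for $|z|\le3$, because a shift by at most $\delta$ takes $[Y]_\delta$ into $[Y]_{2\delta}$. For $|z|>3$ the set in question is empty.
\end{proof}

\begin{lemma}\label{lem:stretch}
Let $\eps$ be small and let $Y$ be $\eps$-thin. Let $e$ be a unit vector and $P$ the orthogonal projection onto $e^\perp$. There is a diffeomorphism $\Psi$, with $\Psi(x)=x$ for $|x|\ge3$, such that
\begin{enumerate}
\item $|\Psi-\id|\le\eps$ and $\|P(D\Psi-I)\|\le\eps$;
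\item $\|D\Psi\|\le\eps^{-b}$ and $\|D^2\Psi\|\le\eps^{-b}$;
\item $J\Psi\ge1/2$ everywhere, and $J\Psi\ge1/\eps$ on $[Y]_{\eps^b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a rotation, $e=e_1$. Apply Lemma \ref{lem:curve} with $\eta=\eps^3$, so that $\delta=\eps^{3a}$. Fix a smooth $\chi:\R^N\to[0,1]$ with $\chi=1$ on $B(0,2)$ and $\chi(x)=0$ for $|x|\ge3$. Put
\[
W(t,z)=\big(t,\,z-\chi(t,z)\gamma(t)\big).
\]
Then $|W-\id|\le\eta$, $\|DW-I\|\le C\eta$ and $\|D^2W\|\le\delta^{-1}$. Thus $W$ is a $2$-bi-Lipschitz diffeomorphism with $JW\ge3/4$.

The set $U=W([Y]_\delta)$ lies in $B(0,2)$ and contains $[W(Y)]_{\delta/2}$. We have $(t,z)\in U$ exactly when $(t,z+\gamma(t))\in[Y]_\delta$. So every line parallel to $e_1$ meets $U$ in length at most $\eta$.

By mollification there is a smooth $u:\R^N\to[0,1]$, supported in $U$ and equal to $1$ on $[W(Y)]_{\delta/4}$, with $\|D^ku\|\le C\delta^{-k}$ for $k=1,2$. Fix a smooth $\Theta$ with $\Theta=0$ on $(-\infty,-2]$, $\Theta=1$ on $[2,\infty)$ and $0\le\Theta'\le1$. Define
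\[
\varphi(t,z)=\frac2\eps\left(\int_{-\infty}^tu(\tau,z)\,d\tau-\Theta(t)\int_{-\infty}^\infty u(\tau,z)\,d\tau\right).
\]
This function vanishes unless $|t|\le2$ and $|z|\le2$. Both integrals lie in $[0,\eta]$, so
\[
|\varphi|\le2\eps^2,\qquad\partial_t\varphi\ge\frac{2u}\eps-2\eps^2,\qquad\|D^k\varphi\|\le C\eps^{-1}\delta^{-k}\quad(k=1,2).
\]
Hence $V=\id+\varphi e_1$ is a diffeomorphism, with $JV=1+\partial_t\varphi\ge2/3+2u/\eps$.

Let $\Psi=V\circ W$. Then $|\Psi-\id|\le2\eps^2+\eps^3$ and $P\Psi=PW$, which gives (1). By the chain rule, $\|D\Psi\|$ and $\|D^2\Psi\|$ are at most $C\eps^{-1}\delta^{-2}=C\eps^{1-b}$, which gives (2). Finally $J\Psi\ge\frac12+\frac3{2\eps}\,u\circ W$, and $u\circ W=1$ on $[Y]_{\delta/8}\supset[Y]_{\eps^b}$. This gives (3).
\end{proof}

\subsection{The correction step}
In the next proposition it is essential that the exponent $c$ does not depend on $C_0$.

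\begin{proposition}\label{prop:step}
There is $c=c(N,s)>1$ with the following property. For every $C_0\ge1$ there are $M\ge2^N$ and $\kappa\in(0,1)$ such that, whenever $X$ is $(s,C_0)$-homogeneous and $g$ is a diffeomorphism with
\[
\|Dg\|\le1,\qquad\|D^2g\|\le1,\qquad Jg\ge\kappa\qquad\text{on }[X]_1,
\]
there is a diffeomorphism $\tilde g$ satisfying
\begin{enumerate}
\item $\tilde g=g$ outside $[X]_{1/2}$, and $|\tilde g-g|\le1$;
\item $\|D\tilde g\|\le2$, $\|D^2\tilde g\|\le M^c$ and $J\tilde g\ge\kappa/M$ on $[X]_1$;
\item $J\tilde g\ge M\kappa$ on $[X]_{M^{-c}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $n=25^N$, $k=2bN+1$ and $c=6k^n$. Choose $M\ge\max(2^n,2^NC_0)$ so that $M^{-2}$ is small. Define
\[
\eps_n=M^{-2},\qquad\eps_{j-1}=\eps_j^k\quad(1\le j\le n),\qquad r=\eps_0,\qquad\kappa=r^{N+1}.
\]
Then $M^c=r^{-3}$. Since $k\ge b+2$,
\begin{equation}\label{eq:scales}
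r\le\eps_{j-1}\le\eps_j^{b+2}\qquad(1\le j\le n).
\end{equation}
Summing a geometric series in the exponent, we also get
\begin{equation}\label{eq:L}
L_j:=\prod_{l=j+1}^n\eps_l^{-b}\le\eps_j^{-b/(k-1)}=\eps_j^{-1/(2N)}\qquad(0\le j\le n).
\end{equation}

\emph{Step 1: short directions.}
Let $\{x_i\}$ be a maximal subset of $X$ with mutual distances greater than $r/2$, and put $B_i=B(x_i,r)$. By comparing volumes, each ball $6B_i$ contains at most $n$ of these points. So we can assign colors $1,\dots,n$ to the indices in such a way that the balls $3B_i$ of any one color are disjoint. All the balls $3B_i$ lie in $[X]_{1/2}$.

Call $i$ \emph{degenerate} if $Jg\le r^N$ at some point of $3B_i$. At such a point the least singular value of $Dg$ is at most $r$. As $\|D^2g\|\le1$, there is then a unit vector $v_i$ with
\begin{equation}\label{eq:short}
|Dg(y)v_i|\le7r\quad\text{for all }y\in3B_i.
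\end{equation}

\emph{Step 2: construction.}
We define diffeomorphisms $\Phi_n,\Phi_{n-1},\dots,\Phi_1$, in this order, so that
\begin{equation}\label{eq:Phi}
|\Phi_j-\id|\le r\eps_j,\quad\|D\Phi_j\|\le\eps_j^{-b},\quad\|D^2\Phi_j\|\le r^{-1}\eps_j^{-b},\quad J\Phi_j\ge\tfrac12.
\end{equation}
Write $T_n=\id$ and $T_j=\Phi_{j+1}\circ\dots\circ\Phi_n$ for $0\le j<n$.

Suppose that $T_j$ has been defined, with $j\ge1$. It is $L_j$-Lipschitz and $|T_j-\id|\le nr\eps_n\le r/4$. Hence $T_j(X)\cap B_i\subset T_j(X\cap2B_i)$ for every $i$. For $0<\delta\le1$, cover $X\cap2B_i$ by balls of radius $\delta r/L_j$ and take their images. By \eqref{eq:L}, this covers $T_j(X)\cap B_i$ by at most
\[
C_0(2L_j/\delta)^s\le2^NC_0\,\eps_j^{-1/2}\delta^{-s}\le\eps_j^{-1}\delta^{-s}
\]
balls of radius $\delta r$. So the set $Y_i=r^{-1}\big((T_j(X)\cap B_i)-x_i\big)$ is $\eps_j$-thin.

For each degenerate $i$ of color $j$, let $\Psi_i$ be given by Lemma \ref{lem:stretch} for $\eps_j$, $Y_i$ and $v_i$, and put
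\[
\Phi_j(x)=x_i+r\,\Psi_i\big((x-x_i)/r\big),\qquad x\in3B_i.
\]
Elsewhere let $\Phi_j=\id$. These balls are disjoint and locally finite, so $\Phi_j$ is a diffeomorphism that maps each of them onto itself. It satisfies \eqref{eq:Phi} and preserves $[X]_1$.

Let $\tilde g=g\circ T_0=g\circ\Phi_1\circ\dots\circ\Phi_n$. Since $T_0=\id$ outside $[X]_{1/2}$ and $|T_0-\id|\le r/4$, assertion (1) holds.

\emph{Step 3: derivatives.}
Let $g_0=g$ and $g_j=g_{j-1}\circ\Phi_j$, so that $g_n=\tilde g$. We show by induction that
\begin{equation}\label{eq:close}
\|Dg_j-Dg\|\le2\eps_j\quad\text{on }[X]_1.
\end{equation}
This is trivial for $j=0$. For $j\ge1$ we need only consider $x\in3B_i$ with $i$ degenerate of color $j$, since $Dg_j=Dg_{j-1}$ at all other points. Put $y=\Phi_j(x)\in3B_i$ and $A=D\Phi_j(x)$, and let $P$ be the projection onto $v_i^\perp$. Then
\begin{align*}
Dg_j(x)-Dg(x)={}&\big(Dg_{j-1}(y)-Dg(y)\big)A+Dg(y)P(A-I)\\
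&+Dg(y)(I-P)(A-I)+\big(Dg(y)-Dg(x)\big).
\end{align*}
We estimate the four terms by the inductive hypothesis, Lemma \ref{lem:stretch}(1), inequality \eqref{eq:short}, and the bound on $D^2g$, respectively. Using \eqref{eq:scales}, the total is at most
\[
2\eps_{j-1}\eps_j^{-b}+\eps_j+14r\eps_j^{-b}+r\le\eps_j+17\eps_j^2\le2\eps_j.
\]
This proves \eqref{eq:close}. In particular $\|D\tilde g\|\le2$ on $[X]_1$.

By \eqref{eq:Phi} and the chain rule, $\|DT_0\|\le L_0$ and $\|D^2T_0\|\le nr^{-1}L_0^2$. Since $L_0\le r^{-1/4}$, on $[X]_1$ we have
\[
\|D^2\tilde g\|\le L_0^2+nr^{-1}L_0^2\le r^{-3}=M^c.
\]

\emph{Step 4: the Jacobian.}
For $x\in[X]_1$,
\begin{equation}\label{eq:J}
J\tilde g(x)=Jg(T_0x)\prod_{j=1}^nJ\Phi_j(T_jx)\ge2^{-n}\kappa\ge\kappa/M,
\end{equation}
which completes (2).

Now let $x\in[X]_{r^3}$. Choose $x'\in X$ with $|x-x'|\le2r^3$, and then $i$ with $|x'-x_i|\le r/2$. For all $j$ we have $T_jx'\in B_i$ and $|T_jx-T_jx'|\le2r^3L_0\le r^2$.

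If $i$ is not degenerate, then $T_0x\in3B_i$ gives $Jg(T_0x)>r^N\ge M^2\kappa$. If $i$ is degenerate of color $j$, then $(T_jx-x_i)/r$ lies within $r\le\eps_j^b$ of $Y_i$, and Lemma \ref{lem:stretch}(3) gives $J\Phi_j(T_jx)\ge1/\eps_j\ge M^2$. In either case the product in \eqref{eq:J} is at least $2^{-n}M^2\kappa\ge M\kappa$. This is (3).
\end{proof}

\subsection{Iteration}
Fix $C_0$, and let $c$, $M$, $\kappa$ be as in Proposition \ref{prop:step}. Given $\alpha$ with $1-\frac1{Nc}\le\alpha<1$, put
\[
\lambda=M^{1/N}\ge2,\qquad\rho=\lambda^{-1/(1-\alpha)}\le M^{-c},
\]
so that $\lambda=\rho^{\alpha-1}$. We say that a diffeomorphism $F$ is \emph{$(\Lambda,\ell)$-adapted} on a set if, on that set,
\[
\|DF\|\le\Lambda,\qquad\|D^2F\|\le\Lambda/\ell,\qquad JF\ge\kappa\Lambda^N.
\]

\begin{lemma}\label{lem:iterate}
Let $X$ be $(s,C_0)$-homogeneous, let $F$ be $(\Lambda,\ell)$-adapted on $[X]_\ell$, and let $k\ge1$ be an integer. There is a diffeomorphism $\tilde F$ such that
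\begin{enumerate}
\item $\tilde F=F$ outside $[X]_{\ell/2}$, and $|\tilde F-F|\le\Lambda\ell/(1-\rho^\alpha)$;
\item $\tilde F$ is $(\lambda^k\Lambda,\rho^k\ell)$-adapted on $[X]_{\rho^k\ell}$;
\item on $[X]_\ell$ we have $\|D\tilde F\|\le2\omega$ and $J\tilde F\ge\kappa M^{-2}\omega^N$, where
\[
\omega=\Lambda\max(\rho^k,d_X/\ell)^{\alpha-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:step} to $g(x)=F(\ell x)/(\Lambda\ell)$ and the set $X/\ell$, and scale back. The new map agrees with $F$ outside $[X]_{\ell/2}$ and differs from it by at most $\Lambda\ell$. On $[X]_\ell$ its derivative has norm at most $2\Lambda$ and its Jacobian is at least $\kappa\Lambda^N/M$. It is $(\lambda\Lambda,\rho\ell)$-adapted on $[X]_{\rho\ell}$, because $2\le\lambda$, $M^c\le1/\rho$ and $M=\lambda^N$.

Perform this step $k$ times. Then (2) holds, and so does (1) since $\lambda\rho=\rho^\alpha$. Where $\rho^{j+1}<d_X/\ell\le\rho^j$ with $0\le j<k$, the map is not changed after step $j+1$, and $\lambda^j\Lambda\le\omega\le\lambda^{j+1}\Lambda$. This gives (3) at such points. At the remaining points (3) follows from (2).
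\end{proof}

\section{Proofs of Theorem \ref{thm:snow} and Corollaries \ref{cor:embed} and \ref{cor:product}}\label{sec:snow}

We start with exponents close to $1$.

\begin{proposition}\label{prop:near}
For every $s\in(0,N)$ there is $\alpha_0=\alpha_0(N,s)<1$ with the following property. If $X\ne\emptyset$, $\dim_AX<s$ and $\alpha_0\le\alpha<1$, then some quasiconformal map satisfies \eqref{eq:snow}.
\end{proposition}

\begin{proof}
Let $\alpha_0=\max(1-\frac1{Nc},\frac sN)$. The set $X$ is $(s,C_0)$-homogeneous for some $C_0$, and we use the corresponding $M,\kappa,\lambda,\rho$.

For $k\ge1$ the map $\lambda^{-k}\id$ is $(\lambda^{-k},\rho^{-k})$-adapted everywhere. Apply Lemma \ref{lem:iterate} to it with $2k$ steps. We obtain a diffeomorphism $F_k$ such that, on all of $\R^N$,
\[
\|DF_k\|\le2\omega_k,\qquad JF_k\ge\kappa M^{-2}\omega_k^N,\qquad\omega_k=\min\big(\lambda^k,\max(\lambda^{-k},d_X^{\alpha-1})\big).
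\]
So every $F_k$ is $K$-quasiconformal with $K=2^NM^2/\kappa$. By \eqref{eq:vol}, uniformly in $k$,
\[
|F_k(x)-F_k(y)|^N\simeq\int_{B(x,|x-y|)}\omega_k^N.
\]
We have $\omega_k\le\max(1,d_X^{\alpha-1})$ and $N(1-\alpha)\le N-s<N-\dim_AX$. By Lemma \ref{lem:weight} and dominated convergence, the integral tends to
\[
\int_{B(x,|x-y|)}d_X^{N(\alpha-1)}\simeq|x-y|^N\big(|x-y|+d_X(x)\big)^{N(\alpha-1)}.
\]
Hence a subsequence of $F_k-F_k(0)$ converges to a quasiconformal map satisfying \eqref{eq:snow}.
\end{proof}

\begin{lemma}\label{lem:compose}
Suppose that $f_1$ satisfies \eqref{eq:snow} for $X$ and $\alpha_1$, and that $f_2$ satisfies it for $X_1=f_1(X)$ and $\alpha_2$. Then $f_2\circ f_1$ satisfies it for $X$ and $\alpha_1\alpha_2$.
\end{lemma}

\begin{proof}
For $z\in X$ and any $x$ we have $|f_1(z)-f_1(x)|\simeq|z-x|^{\alpha_1}$. Hence $d_{X_1}(f_1(x))\simeq d_X(x)^{\alpha_1}$. Put $D=|x-y|+d_X(x)$. One of the two summands is at least $D/2$, so
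\[
|f_1(x)-f_1(y)|+d_{X_1}(f_1(x))\simeq|x-y|D^{\alpha_1-1}+d_X(x)^{\alpha_1}\simeq D^{\alpha_1}.
\]
Therefore
\[
|f_2(f_1(x))-f_2(f_1(y))|\simeq|x-y|D^{\alpha_1-1}D^{\alpha_1(\alpha_2-1)}=|x-y|D^{\alpha_1\alpha_2-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:snow}]
Assume (1). Fix $s$ with $\alpha^{-1}\dim_AX<s<N$, and then an integer $k$ with $\alpha^{1/k}\ge\alpha_0(N,s)$. Starting from $X_0=X$, apply Proposition \ref{prop:near} to $X_{j-1}$ with exponent $\alpha^{1/k}$, call the resulting map $f_j$, and put $X_j=f_j(X_{j-1})$. This can be done for $j=1,\dots,k$, because
\[
\dim_AX_j=\alpha^{-j/k}\dim_AX<s\qquad(0\le j\le k).
\]
By Lemma \ref{lem:compose}, the quasiconformal map $f_k\circ\dots\circ f_1$ satisfies (3).

Clearly (3) implies (2). If (2) holds, then $\dim_AX=\alpha\dim_Af(X)\le\alpha N<N$. Quasiconformal maps preserve this last strict inequality, so $\dim_Af(X)<N$, and (1) follows.

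Finally, \eqref{eq:snow} gives $\|Df\|\lesssim d_X^{\alpha-1}$ almost everywhere, so the Sobolev assertion follows from Lemma \ref{lem:weight}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
If $N>m/\alpha$, apply Theorem \ref{thm:snow} to $X=\R^m\times\{0\}$.

The converse is a standard blow-up argument. Suppose that $g:\R^m\to\R^N$ satisfies $|g(x)-g(y)|\simeq|x-y|^\alpha$. Then $\calH^{m/\alpha}(g(\R^m))>0$, so $N\ge m/\alpha$. If equality holds, the closed set $g(\R^m)$ has a Lebesgue density point $g(x_0)$. A subsequence of the maps $x\mapsto k^\alpha\big(g(x_0+x/k)-g(x_0)\big)$ converges locally uniformly to a map obeying the same two-sided estimate. Its image is closed, and is dense by the choice of $x_0$. So it is a homeomorphism of $\R^m$ onto $\R^N$, which is impossible because $m<N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
Let $\alpha=(d+t)/((1-\eps)N)$, which is less than $1$ for small $\eps$. Since $\dim_A(E\times S)\le d+t<\alpha N$, Theorem \ref{thm:snow} applies to $X=E\times S$.
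\end{proof}

\section{Proofs of Theorems \ref{thm:ae} and \ref{thm:exc}}\label{sec:translates}

\begin{proof}[Proof of Theorem \ref{thm:exc}(1)]
Suppose that $y\in\calE$. In case \eqref{eq:up}, inequality \eqref{eq:GV} for $f$ gives $d'<pd/(p-N+d)$. In case \eqref{eq:down}, the same inequality for $f^{-1}$ gives $d<qd'/(q-N+d')$. Each of these is equivalent to $\beta>d$. So we may assume that $\beta>d$. Fix $\tau\in(\beta,N)$; it suffices to show that $\dim_H\calE\le\tau$.

\emph{Expansion.}
Put $\sigma=d'(p-N+\tau)/p$. Since $\tau>\beta$ we have $\sigma>d$, so $\calH^\sigma(E)=0$. This is the only property of $E$ we use, so by countable stability we may assume that $E$ is bounded. Choose balls $B_i$ meeting $E$, with radii $r_i\le1$, such that $\sum r_i^\sigma<\infty$ and each point of $E$ lies in infinitely many $B_i$. The function
\[
G(y)=\sum_i\big(\diam f(y+B_i)\big)^{d'}
\]
is Borel. If $G(y)<\infty$ then $\calH^{d'}(f(y+E))=0$. Thus $\calE\subset\{G=\infty\}$.

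Let $\nu$ be any $\tau$-Frostman measure, and let $\Omega$ be a ball containing $y+B_i$ for all $i$ and all $y$ in the support of $\nu$. By \eqref{eq:morrey} and Fubini's theorem,
\[
\int\big(\diam f(y+B_i)\big)^p\,d\nu(y)\lesssim r_i^{p-N}\int_\Omega\nu(x-B_i)\,\|Df(x)\|^p\,dx\lesssim r_i^{p-N+\tau}.
\]
As $d'<p$, H\"older's inequality gives $\int G\,d\nu\lesssim\sum r_i^\sigma<\infty$. So the Borel set $\{G=\infty\}$ carries no $\tau$-Frostman measure, and its dimension is at most $\tau$.

\emph{Compression.}
Put $\theta=(q-\tau)/(q-N)$. Since $\tau>\beta$ we have $\theta<d/d'$. Define a locally finite measure and a Borel set by
\[
\mu_f(A)=\int_{f(A)}\|Df^{-1}\|^q,\qquad Z=\Big\{z:\limsup_{r\to0}r^{-\tau}\mu_f(B(z,r))>1\Big\}.
\]
The set $Z$ has locally finite $\calH^\tau$ measure by the $5r$-covering lemma (see \cite[Theorem 6.9]{Ma}). So $\dim_HZ\le\tau$.

Let $z\notin Z$, let $w$ be close to $z$, and put $R=|f(z)-f(w)|$. By \eqref{eq:qs} for $f^{-1}$, we have $B(f(z),R)\subset f(B(z,H|z-w|))$. Inequality \eqref{eq:morrey} for $f^{-1}$ now gives
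\[
|z-w|^q\lesssim R^{q-N}\mu_f\big(B(z,H|z-w|)\big)\lesssim R^{q-N}|z-w|^\tau.
\]
Thus $|f(z)-f(w)|\gtrsim|z-w|^\theta$ whenever $|z-w|$ is less than some $r(z)>0$. Splitting $\R^N\setminus Z$ into countably many pieces on which $r(z)$ exceeds the diameter, we get
\begin{equation}\label{eq:offZ}
\dim_Hf(A)\ge\theta^{-1}\dim_HA\quad\text{for all }A\subset\R^N\setminus Z.
\end{equation}

Choose $\sigma\in(\theta d',d)$ and a $\sigma$-Frostman measure $\mu$ on $E$. If $\mu(Z-y)=0$, then $\dim_H((y+E)\setminus Z)\ge\sigma$, and \eqref{eq:offZ} shows that $y\notin\calE$. So $\calE$ lies in the Borel set $Y=\{y:\mu(Z-y)>0\}$.

If $\dim_HY>\tau$, then $Y$ carries a Frostman measure $\nu$ of exponent greater than $\tau$. This measure vanishes on all translates of $Z$, so
\[
0<\int\mu(Z-y)\,d\nu(y)=\int\nu(Z-x)\,d\mu(x)=0,
\]
a contradiction. Hence $\dim_H\calE\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
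The set of $y$ with $\dim_Hf(y+E)\ne d$ is the union of the sets $\calE$ over rational $d'\in(0,N)\setminus\{d\}$. Each of them is empty or has dimension at most $\beta<N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exc}(2)]
Fix $\tau$ with $\max(d,t)<\tau<\beta$. For a large integer $L$ let $k=\lfloor L^{\tau/N}\rfloor$, so that $4k\le L$. Put
\[
\Gamma=\Big\{\sum_{j\ge1}a_jL^{-j}:a_j\in\{1,3,\dots,2k-1\}^N\Big\},\qquad X=\Gamma+\Gamma.
\]
The set $X$ has the same form as $\Gamma$, with digit set $\mathcal D=\{2,4,\dots,4k-2\}^N$. Both are Ahlfors regular Cantor sets. Their dimensions are $N\log k/\log L$ and $s=N\log(2k-1)/\log L$, and both tend to $\tau$ as $L\to\infty$. Fix $L$ so that
\[
\max(d,t)<\dim_H\Gamma\le s<\beta.
\]
By a theorem of Mattila and Saaranen \cite{MS}, a compact Ahlfors regular set has compact Ahlfors regular subsets of every smaller positive dimension. Let $E\subset\Gamma$ be such a subset of dimension $d$. Then $y+E\subset X$ for all $y\in\Gamma$. In each case we find $f$ with $\Gamma\subset\calE$.

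In case \eqref{eq:up}, the inequality $s<\beta$ allows us to choose $\alpha<d/d'$ with $p(1-\alpha)<N-s$. Then $s<\alpha N$. Theorem \ref{thm:snow} gives $f\in W^{1,p}_\loc$ with $\dim_Hf(y+E)=d/\alpha>d'$ for all $y\in\Gamma$.

In case \eqref{eq:down}, choose $\theta>d/d'$ with $s<q-(q-N)\theta$. We use the construction of \cite{GV}. The maps $S_a(x)=(a+x)/L$, $a\in\mathcal D$, take $Q=[0,1]^N$ to disjoint cubes in the interior of $Q$. Let $S_a'$ be the homothety of ratio $L^{-\theta}$ taking $Q$ to a cube concentric with $S_a(Q)$. Radial interpolation in slightly larger disjoint cubes gives a bi-Lipschitz homeomorphism $f_1$ that equals the identity outside $Q$ and equals $S_a'\circ S_a^{-1}$ on each $S_a(Q)$.

Define $f_{j+1}=S_a'\circ f_j\circ S_a^{-1}$ on $S_a(Q)$, and $f_{j+1}=f_1$ elsewhere. These maps have the same dilatation as $f_1$, and they converge uniformly to a quasiconformal map $f$. Points of $X$ that are first separated in generation $j$ have distance $\simeq L^{-j}$, and their images have distance $\simeq L^{-j\theta}$. So $\dim_Hf(y+E)=d/\theta<d'$ for $y\in\Gamma$.

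In generation $j$ there are $L^{js}$ image cubes, of side $L^{-j\theta}$. On them, outside the cubes of the next generation, $\|Df^{-1}\|\lesssim L^{j(\theta-1)}$. Hence
\[
\int_Q\|Df^{-1}\|^q\lesssim\sum_{j\ge0}L^{j(s-N\theta+q(\theta-1))}<\infty.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:gauge}}\label{sec:gauge}

As in \cite[Section 8]{BHW}, we bend a nested family of tubes at very sparse scales. Lemma \ref{lem:iterate} replaces the nearly conformal maps used there.

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
All affine $m$-planes are $(N-1,C_0)$-homogeneous, with $C_0=C_0(N)$. Use the constants $c,M,\kappa,\lambda,\rho$ of Section \ref{sec:jac} for $s=N-1$ and $\alpha=1-\frac1{Nc}$. They depend only on $N$, and $N(1-\alpha)<1\le N-m$. Put
\[
\Lambda_k=\prod_{j=1}^{k-1}\lambda^j,\qquad v_k=\prod_{j=1}^{k-1}(\rho^j/N)^{N-m}.
\]

\emph{Construction.}
We define finite families $\calQ_k$ of nonoverlapping closed cubes of side $2\ell_k$ in $\R^{N-m}$, of total volume $v_k$. We also define diffeomorphisms $F_k$ that are $(\Lambda_k,\ell_k)$-adapted on $\R^m\times Q$ for every $Q\in\calQ_k$. Let $F_1=\id$, and let $\calQ_1$ be a subdivision of $[0,1]^{N-m}$.

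Given $Q\in\calQ_k$, let $X_Q$ be the $m$-plane over its center. Let $Q'$ be the concentric cube obtained by scaling $Q$ by $\rho^k/N$. Then
\[
\R^m\times Q'\subset[X_Q]_{\rho^k\ell_k}\subset[X_Q]_{\ell_k}\subset\R^m\times Q.
\]
Apply Lemma \ref{lem:iterate}, with $k$ steps, around each plane $X_Q$. The modifications take place in the interiors of different tubes, and together they define $F_{k+1}$. Subdivide the cubes $Q'$ to form $\calQ_{k+1}$. Since $\ell_{k+1}\le\rho^k\ell_k$, the map $F_{k+1}$ is adapted as required.

The numbers $\Lambda_k$ and $v_k$ do not depend on the subdivisions. So, with $R_k=\Lambda_k\ell_k$, we can make the subdivisions so fine that
\begin{equation}\label{eq:fine}
R_{k+1}\le\rho^kR_k,\qquad h(t)\ge k\,t^{N-m}/v_{k+1}\quad\text{for }0<t\le\ell_k.
\end{equation}
By Lemma \ref{lem:iterate}, every $F_k$ is $K$-quasiconformal with $K=2^NM^2/\kappa$, and $|F_{k+1}-F_k|\lesssim R_k$. Hence $F_k$ converges uniformly to a $K$-quasiconformal map $f$, and $|f-F_{k+1}|\lesssim\rho^kR_k$.

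\emph{The size of $S$.}
Let $S=\bigcap_k\bigcup_{Q\in\calQ_k}Q$. Let $\nu$ be the probability measure on $S$ that gives equal mass to the cubes of each generation. If $\ell_{k+1}\le t\le\ell_k$, a ball of radius $t$ meets cubes of $\calQ_{k+1}$ of total volume $\lesssim t^{N-m}$. By \eqref{eq:fine}, its $\nu$-measure is $\lesssim t^{N-m}/v_{k+1}\le h(t)/k$. So $S$ has infinite Hausdorff $h$-measure.

\emph{Unrectifiability.}
Fix $y\in S$ and put $\Pi=\R^m\times\{y\}$. For each $k$, the plane $\Pi$ lies within $\rho^k\ell_k$ of some $X_Q$ with $Q\in\calQ_k$. Let $x,x'\in\Pi$ satisfy $|x-x'|=\tau\ell_k$, where $\rho^k\le\tau\le1/2$. By \eqref{eq:vol}, Lemma \ref{lem:iterate}(3) and Lemma \ref{lem:weight},
\[
|F_{k+1}(x)-F_{k+1}(x')|\simeq\tau^\alpha R_k.
\]
For fixed $\tau$ and large $k$ the same holds for $f$. In view of \eqref{eq:qs}, there is $C_1=C_1(N)$ such that, for each $\tau\in(0,1/2]$, all sufficiently large $k$, and all $x,x'\in\Pi$,
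\begin{equation}\label{eq:two}
\begin{aligned}
|x-x'|\ge\tau\ell_k&\ \Longrightarrow\ |f(x)-f(x')|\ge C_1^{-1}\tau^\alpha R_k,\\
|x-x'|\le\tau\ell_k&\ \Longrightarrow\ |f(x)-f(x')|\le C_1\tau^\alpha R_k.
\end{aligned}
\end{equation}

Fix an integer $T\ge2$ with $T^{1-\alpha}>2C_1^2$, and put $\delta_k=C_1^{-1}T^{-2\alpha}R_k$. Note that $\delta_k\to0$. For large $k$, consider points $w_0,\dots,w_T\in f(\Pi)$ with $|w_i-w_{i-1}|<\delta_k$ for all $i$. By \eqref{eq:two} with $\tau=T^{-2}$, consecutive preimages are less than $T^{-2}\ell_k$ apart. By \eqref{eq:two} with $\tau=T^{-1}$,
\begin{equation}\label{eq:chain}
|w_T-w_0|\le C_1T^{-\alpha}R_k<T\delta_k/2.
\end{equation}

Suppose that $f(\Pi)$ has a $j$-rectifiable subset of positive $\calH^j$ measure. Then $f(\Pi)$ meets some $j$-dimensional $C^1$ submanifold in a set of positive measure \cite[3.2.29]{Fe}. Near a density point of this set, for every sufficiently small $\delta$, we can choose $w_0,\dots,w_T\in f(\Pi)$ within $\delta/10$ of consecutive points spaced $3\delta/4$ apart along a tangent line. Their steps are less than $\delta$, while $|w_T-w_0|\ge T\delta/2$. Taking $\delta=\delta_k$ contradicts \eqref{eq:chain}.
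\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

\subsection{Condition $N^{-1}$}
Theorem 1.2 of \cite{BHW} states that a quasisymmetric map between Ahlfors $D$-regular spaces preserves the dimension of $\mathrm{mod}_{D/d}$-almost every bounded Ahlfors $d$-regular set, provided that its inverse preserves null sets. Whether the proviso is needed is left open there. A standard singular measure shows that it is. The same example shows that Theorem \ref{thm:ae} fails for quasisymmetric maps of $\R$.

\begin{proposition}
Let $D>1$ and $0<d<D$. There is a quasisymmetric self-map of the Ahlfors $D$-regular space $(\R,|x-y|^{1/D})$ that lowers the dimension of every member of a family of compact Ahlfors $d$-regular sets of positive $D/d$-modulus.
\end{proposition}

\begin{proof}
Snowflaking the metric preserves quasisymmetry and multiplies all dimensions by $D$. So we work in the Euclidean metric, with a compact Ahlfors $\sigma$-regular set $E\subset[0,1]$, where $\sigma=d/D$.

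Let $\mu$ give mass $1$ to each interval $[j,j+1]$, and divide the mass of each triadic subinterval among its three children in the proportions $\frac14,\frac12,\frac14$. Adjacent triadic intervals of equal length have masses within a factor $2$ of each other. So $\mu$ is doubling, and $f(x)=\int_0^xd\mu$ is quasisymmetric.

A triadic interval $I\subset[0,2]$ of length $3^{-k}$ meets $y+E$ for a set of $y$ of measure $\lesssim3^{k(\sigma-1)}$. Summing over these intervals,
\[
\int_0^1\sum_{I\cap(y+E)\ne\emptyset}\mu(I)^\tau\,dy\lesssim\big(3^{\sigma-1}(2\cdot4^{-\tau}+2^{-\tau})\big)^k.
\]
By strict concavity the base on the right is less than $1$ when $\tau=\sigma$, and hence for some $\tau<\sigma$. Summing over $k$ shows that $\dim_Hf(y+E)\le\tau$ for almost every $y\in[0,1]$. By \cite[Lemma 3.3]{BHW}, the translates of $E$ by a set of positive measure have positive modulus for every exponent at least $1$.
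\end{proof}

\subsection{Dilatation and weaker hypotheses}
The dilatation produced by our construction is very large, even when $\alpha$ is close to $1$.

\begin{question}
For a fixed set with $\dim_AX<N$, can the dilatation in Theorem \ref{thm:snow} be made to tend to $1$ as $\alpha\to1$?
\end{question}

By \eqref{eq:snow}, the weight $d_X^{-\gamma}$ is comparable to a quasiconformal Jacobian whenever $0<\gamma<N-\dim_AX$. These are $A_1$ weights by Lemma \ref{lem:weight}. Bishop \cite{Bi2} showed that a general $A_1$ weight need not be comparable to such a Jacobian. We do not know whether a one-sided form of Theorem \ref{thm:snow} survives without porosity.

\begin{question}
Let $0<\alpha<1$, and let $X\subset\R^N$ be compact, with upper box dimension less than $\alpha N$. Is there a quasiconformal map of $\R^N$ with $|f(x)-f(y)|\gtrsim|x-y|^\alpha$ for all $x,y\in X$?
\end{question}

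\end{document}
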